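\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}
\def\g{\mathfrak g}\def\f{\mathfrak f}\def\n{\mathfrak n}\def\s{\mathfrak s}
\def\p{\mathfrak p}\def\fa{\mathfrak a}
\def\fsl{\mathfrak{sl}}\def\fso{\mathfrak{so}}\def\fsp{\mathfrak{sp}}
\def\C{\mathbb C}\def\Z{\mathbb Z}\def\T{\mathcal T}\def\K{\mathcal K}
\def\0{{\bar 0}}\def\1{{\bar 1}}\def\l{\lambda}
\def\oT{\overline{\mathcal T}}\def\oN{\overline N}
\DeclareMathOperator{\sdim}{sdim}\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Hom}{Hom}\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Ext}{Ext}\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Ber}{Ber}\DeclareMathOperator{\gr}{gr}
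\DeclareMathOperator{\Ker}{Ker}\DeclareMathOperator{\im}{Im}

\begin{document}
\title{Tensor products and superdimensions for the basic classical Lie superalgebras}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We study the problem of decomposing tensor products of simple modules over a basic classical Lie superalgebra, up to summands of superdimension zero. We construct a Hodge structure on every finite-dimensional simple module. We deduce, in any defect, that the Duflo--Serganova fiber functor embeds the resulting semisimple category fully into equivariant sheaves on a projective space. This solves the problem for $F(4)$, $G(3)$ and $GL(n|n)$. For $GL(n|n)$ it proves the conjectures of Heidersdorf and Weissauer on connectedness and on invertible objects, and it corrects their structure theorem.
\end{abstract}

\section{Introduction}

V. Kac asked for the superdimensions of the simple modules over the classical Lie superalgebras, and for a description of the indecomposable modules (see \cite{K}). For $F(4)$ and $G(3)$ both questions were answered by L. Martirosyan \cite{M}. She found that the atypical blocks are tame, and that an atypical simple module has superdimension $\pm\dim L_\mu$ or $\pm2\dim L_\mu$ for a simple module $L_\mu$ over $\fsl(3)$ or $\fsl(2)$.

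In defect at least two there are wild blocks, and the indecomposable modules cannot be listed. One problem joins the two questions and makes sense in every defect: \emph{decompose a tensor product of simple modules into indecomposable ones, disregarding the summands of superdimension zero}. By Deligne's theorem \cite{D2}, the answer is the representation theory of some supergroup all of whose representations are semisimple. The non-zero superdimensions are those of its irreducible representations. The problem is to find this group.

The closest earlier work is that of T. Heidersdorf and R. Weissauer \cite{HW1,HW2}, who studied the group $H_n$ attached to $GL(n|n)$. Part of their description depends on a hypothesis on $\pi_0(H_n)$. They conjectured that every invertible object is a power of the Berezinian and that $H_n$ is connected. Their structure theorem asserts that the connected derived group is a product of classical groups in their standard representations, one for each simple module up to duality and Berezinian twist.

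Our main result, Theorem \ref{full}, holds for the basic classical Lie superalgebras of all types and all defects. It says that tensor products of simple modules decompose exactly as their fibers do, once the fibers are assembled into a sheaf. We use it to find the group for $F(4)$ and $G(3)$, which explains the formula of \cite{M}, and for $GL(n|n)$. The conjectures above are true. The structure theorem of \cite{HW2}, however, has to be corrected for $n\geq4$, because infinitely many simple modules turn out to be exterior powers of other simple modules. For the remaining superalgebras of defect at least two we prove Theorem \ref{full}, but we do not list the simple factors of the group.

The new tool is Theorem \ref{hodge}. Its proof imitates the construction of harmonic metrics and Hodge structures on local systems by Corlette and Simpson \cite{C,Si}, and its equations generalize those of \cite{ADHM}. Corollary \ref{HL}(2) is a variant of a lemma on polarized Lefschetz modules from \cite{Sa,GN}. We rely on the splitting subgroups of Serganova, Sherman and Vaintrob \cite{SS1,SV,SSV}. The induction on $n$ in \S\ref{derived} follows the strategy of \cite{HW2}.

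\section{Main results}

Throughout, $G$ is $GL(m|n)$ or a connected complex algebraic supergroup with reductive even part whose Lie superalgebra $\g$ is $\mathfrak{osp}(m|2n)$, $F(4)$, $G(3)$, or $D(2,1;\alpha)$ with $\alpha$ real. We assume that the defect $r$ is positive. Modules are finite-dimensional unless stated otherwise, and morphisms are even.

\subsection{Hodge structures}

Fix a maximal compact subgroup $K\subset G_\0$. In \S\ref{compact} we choose a $K$-invariant antilinear map $\sigma:\g_\1\to\g_\1$ with $\sigma^2=-1$. A dagger denotes the ordinary adjoint for a positive definite Hermitian inner product.

\begin{definition}
A \emph{Hodge module} is a $G$-module with a $K$-invariant inner product and a $G_\0$-stable orthogonal decomposition $M=\bigoplus_{p\in\Z}M^p$, where $M^p$ has parity $p$, such that every $x\in\g_\1$ acts as
\begin{equation}\label{H}
x=x^++x^-,\qquad x^\pm M^p\subset M^{p\pm1},\qquad (x^+)^\dagger=(\sigma x)^-.
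\end{equation}
\end{definition}

\begin{theorem}\label{hodge}
Every simple $G$-module has the structure of a Hodge module.
\end{theorem}

\subsection{The fiber functor}

Let $\T$ be the category of direct summands of direct sums of tensor products of simple $G$-modules. A morphism $\varphi:M\to M'$ is \emph{negligible} if $\psi\varphi$ has supertrace zero for all $\psi:M'\to M$. The quotient $\oT$ of $\T$ by the negligible morphisms is a semisimple tensor category. Its simple objects are the indecomposable modules in $\T$ of non-zero superdimension.

Choose mutually orthogonal, linearly independent isotropic roots $\beta_1,\dots,\beta_r$, and put
$$\f=\bigoplus_{i=1}^r(\g_{\beta_i}\oplus\g_{-\beta_i}).$$
Let $T$ be the smallest torus whose Lie algebra contains $[\f,\f]$. Let $D$ be the subgroup with even part $T$ and odd part $\f$, and put $N=N_G(T)$ and $\oN=N/D$.

For $x\in\f$ the \emph{fiber} of $M$ is $M_x=\Ker x/(\im x\cap\Ker x)$, see \cite{DS,GHSS}. The space $M^T$ is a module over the exterior algebra $\Lambda(\f)$. Let $S=\C[\f]$, graded by polynomial degree. On the space $M^T\otimes S$ of polynomial maps $s:\f\to M^T$ there is a differential $(ds)(x)=x\cdot s(x)$. Let $E(M)$ be the double dual over $S$ of its cohomology. It is a graded reflexive $S$-module with an action of $\oN$, or equivalently an equivariant reflexive sheaf on $\mathbb P^{2r-1}$. Its fiber at a very general point $x$ is $M_x$.

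\begin{theorem}\label{full}
For $M,M'\in\T$, every $\oN$-equivariant $S$-linear map $E(M)\to E(M')$ of degree zero comes from a morphism of $G$-modules $\varphi:M\to M'$. Moreover, $E(\varphi)=0$ if and only if $\varphi$ is negligible. Thus $E$ is a fully faithful tensor functor on $\oT$.
\end{theorem}

In particular, an indecomposable $M\in\T$ has non-zero superdimension if and only if its very general fiber is non-zero.

\subsection{Tensor products for $F(4)$ and $G(3)$}

Let $J$ be the normalizer of the diagonal torus $J^\circ$ in $SL(2)$.

\begin{theorem}\label{one}
(1) If $r=1$, every module in $\T$ is the direct sum of a projective module and of simple modules of non-zero superdimension.

(2) Let $\g=F(4)$ or $G(3)$, with $G_\0$ simply connected. Then $\oT$ is equivalent to the category of representations of $\oN$ in super vector spaces, and
\begin{align*}
\oN&\cong\{(\varphi,j)\in\Aut(\fsl(3))\times J\mid \varphi\text{ is inner}\iff j\in J^\circ\}&&\text{for }F(4),\\
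\oN&\cong SO(3)\times J&&\text{for }G(3).
\end{align*}
\end{theorem}

So the atypical simple modules correspond, up to parity, to the irreducible representations of $\oN$. The factor $2$ in the formula of \cite{M} is the number of components of $\oN$. The special weights of \cite{M} correspond to the representations that remain irreducible on the identity component.

\subsection{Tensor products for $GL(n|n)$}\label{mainGL}

For integers $\l_1\geq\dots\geq\l_n$, let $X_\l$ be the simple module with an even highest weight vector of weight $(\l_1,\dots,\l_n\,|-\l_n,\dots,-\l_1)$. Up to parity these are all the simple modules of non-zero superdimension \cite{Se,HW1}. We identify $\l$ with its \emph{cup diagram}. This consists of $n$ non-crossing cups with endpoints in $\Z$ and left endpoints $\l_i+1-i$, such that every integer enclosed by a cup is an endpoint. Two diagrams are \emph{equivalent} if they differ by a translation or a reflection of $\Z$. A diagram is \emph{symmetric} if some reflection preserves it. Let $\ell(\l)$ be the number of innermost cups.

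If $\ell(\l)=1$, then $X_\l$ is a power of the even Berezinian character $\Ber$. If $\ell(\l)=2$, then up to translation $\l=\l(a,b,d)$, the diagram formed by $b$ nested cups, then $d$ free points, then $a$ nested cups, all enclosed in $n-a-b$ further nested cups. Here $a,b\geq1$, and $(a+b,d)$ lies in
$$I_n=\{(k,0)\mid2\leq k\leq n\}\cup\{(n,d)\mid d\geq1\}\qquad(n\geq2),\qquad I_1=\emptyset.$$

Let $\T_n^+\subset\T$ be generated by the $X_\l$ under tensor products, sums and summands. Its image in $\oT$ is the category of representations of a pro-reductive group $H_n$. Let $V_\l$ be the irreducible representation given by $X_\l$, so that $\dim V_\l=\sdim X_\l$. Let $G_n$ be the derived group of $H_n$.

\begin{theorem}\label{GL}
(1) The group $H_n$ is connected, and its characters are the powers of $\Ber$. In particular every $V_\l$ is irreducible over $G_n$.

(2) We have
$$G_n\cong\prod_{(k,d)\in I_n}SL(k)\ \times\prod_{\ell(\l)\geq3}G_\l,$$
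where $\l$ runs over the equivalence classes. Here $G_\l=SL(V_\l)$ if $\l$ is not symmetric. If $\l$ is symmetric, $G_\l$ is $SO(V_\l)$ or $Sp(V_\l)$, according to the symmetry of the pairing of $X_\l$ with itself into a power of $\Ber$.

(3) On $V_{\l(a,b,d)}$ the group $G_n$ acts through the factor indexed by $(a+b,d)$, as $\Lambda^a\C^{a+b}$. If $\ell(\l)\geq3$, it acts on $V_\l$ through $G_\l$. Equivalent diagrams give isomorphic or dual representations.
\end{theorem}

Hence the summands of non-zero superdimension in any tensor product of simple modules are given by the branching rules for tensor products over the classical groups. For example, $\Lambda^2X_{(3,0,0,0)}\cong X_{(2,2,0,0)}$ in $\oT$, and the derived group of $X_{(3,3,0,0,0)}$ is $SL(5)$ rather than $SL(10)$. These are the first relations missing from \cite{HW2}.

\section{Preliminaries}

\subsection{Negligible morphisms}

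A morphism between indecomposable modules is non-negligible if and only if it is an isomorphism and the superdimension is non-zero (see \cite{EO}). A morphism $M\to M'$ is negligible if and only if the corresponding morphism $\C\to M^*\otimes M'$ is. We call a module negligible if its identity is negligible.

\subsection{The defect subgroup}\label{defect}

The Lie superalgebra $\n=\g^T$ of $N$ is the sum of the Cartan subalgebra, of $\f$, and of a subalgebra commuting with $\f$ which is a reductive Lie algebra or $\mathfrak{osp}(1|2l)$ (see \cite{DS} and \cite[\S3]{SS1}). A non-zero odd element of $\mathfrak{osp}(1|2l)$ has non-zero nilpotent square. So $\f$ is the set of elements of $\n_\1$ with semisimple square. It follows that $D$ is normal in $N$, and that all representations of $\oN$ are semisimple.

The group $N$ acts on the complex $M^T\otimes S$. An element $y\in\f$ acts on it as the commutator of $\partial_y$ and $d$. So $D$ acts trivially on $E(M)$.

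\begin{theorem}[\cite{SS1,SV}, see also \cite{SSV}]\label{split}
The constants are a direct summand of the $G$-module $\C[G/D]$, and hence of $\C[G/N]$. In particular, restriction from $G$ to $D$ is injective on $\Ext$ groups.
\end{theorem}

We call $x\in\f$ \emph{very general} if no non-trivial character of $T$ vanishes on $x^2$. This removes countably many quadrics. For such $x$, the fiber $M_x$ is the cohomology of $x$ on $M^T$.

We use the following case of the localization theorem of \cite{SS2}. Let an odd vector field $x$ on a smooth affine supervariety $Y$ have semisimple square and a single zero, and let it act invertibly on the tangent space there. Then evaluation at the zero is an isomorphism $\C[Y]_x\to\C$. The next lemma is a case of the third Sylow theorem of \cite{SSV}.

\begin{lemma}\label{point}
If $x$ is very general, then $\C[G/N]_x=\C$.
\end{lemma}
\begin{proof}
If $x$ vanishes at $gN$, then $g^{-1}xg\in\n_\1$, and hence $g^{-1}xg\in\f$. Since $T$ is the smallest torus whose Lie algebra contains $x^2$, we get $g^{-1}Tg\subset T$. So $g\in N$. Finally, $x^2$ is invertible on $\g/\n$.
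\end{proof}

\subsection{The compact form}\label{compact}

Choose the invariant form on $\g$ to be real on $\operatorname{Lie}K$, and let $\omega$ be its symplectic restriction to $\g_\1$. The image of $K$ lies in a maximal compact subgroup of $Sp(\g_\1)$. So there is a $K$-invariant antilinear map $\sigma$ with $\sigma^2=-1$ and $\omega(\sigma x,\sigma y)=\overline{\omega(x,y)}$, such that $\omega(x,\sigma y)$ is an inner product.

On $\g_\0$, let $\sigma$ be the conjugation fixing $\operatorname{Lie}K$. The identity $(a,[x,y])=\omega([a,x],y)$ shows that $\sigma[x,y]=[\sigma x,\sigma y]$. We take the Cartan subalgebra to be $\sigma$-stable. Then $\sigma\g_\beta=\g_{-\beta}$, and so $\sigma\f=\f$.

\subsection{Degenerations of Hodge structures}

Let $h$ be a non-degenerate Hermitian form on a space $V$. A finite decreasing filtration $F$ is \emph{polarized} if $V$ is the direct sum of the spaces $F^j\cap(F^{j+1})^\perp$, and $(-1)^jh$ is positive definite on the $j$-th one. These positive forms define the \emph{Hodge norm}. Put $\bar F^j=(F^{1-j})^\perp$.

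\begin{theorem}[{Schmid \cite[\S6]{Sc}; see \cite{SaSc} for complex coefficients}]\label{schmid}
Let $C$ be a nilpotent $h$-self-adjoint operator with $CF^j\subset F^{j-1}$. Suppose that $e^{tC}F$ is polarized for all $t\geq0$, with Hodge norm $\|\cdot\|_t$. Let $W$ be the monodromy filtration of $C$, centered at $0$. Then:

(1) $W_k=\{v\mid\|v\|_t^2=O(t^k)\text{ as }t\to\infty\}$.

(2) $(W,F,\bar F)$ is a complex mixed Hodge structure.

(3) For $k\geq0$, the Hodge components of $\Ker C^{k+1}\subset\gr^W_kV$ are orthogonal for $h(C^k\cdot,\cdot)$. On the component of type $(j,k-j)$ this form is definite of sign $(-1)^j$.
\end{theorem}

Indeed, $e^{isC}$ preserves $h$ for real $s$, so the hypothesis says that $e^{zC}F$ is a nilpotent orbit. We also use that the weight filtration of a complex mixed Hodge structure has a functorial splitting \cite[\S1.2]{D1}.

\section{Hodge structures on simple modules}

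Let $x_a$ be an orthonormal basis of $\g_\1$. Then $\sigma x_a$ is also one, and therefore
\begin{equation}\label{anti}
\sum_a x_a\otimes\sigma x_a=-\sum_a\sigma x_a\otimes x_a.
\end{equation}
For linear maps $P,Q:\g_\1\to\End M$, put $\mu(P,Q)=\sum_aP(x_a)Q(\sigma x_a)$. Braces denote the anticommutator, and $\tr$ is the ordinary trace.

\begin{lemma}\label{trace}
For any $Q$, the operators $R(x,y)=\{Q(x),Q(y)\}$ satisfy
$$\sum_{a,b}\tr R(x_a,x_b)R(\sigma x_a,\sigma x_b)=-2\tr\mu(Q,Q)^2.$$
\end{lemma}
\begin{proof}
Write $Q_a=Q(x_a)$ and $Q'_a=Q(\sigma x_a)$. The left side is
$$2\sum\tr Q_aQ_bQ'_aQ'_b+2\sum\tr Q_aQ_bQ'_bQ'_a.$$
In the first sum, move $Q_a$ to the end and apply \eqref{anti}. This shows that the sum equals its own negative. By \eqref{anti} the second sum is $\sum_a\tr Q'_aQ_a\,\mu(Q,Q)=-\tr\mu(Q,Q)^2$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{hodge}]
Let $M$ be simple. Fix a $K$-invariant inner product with $M_\0\perp M_\1$, and let $\pi$ denote the action of $\g_\0$.

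\emph{Step 1: a minimal vector.} The $G$-module structures extending the action of $G_\0$ form a closed subset of $\Hom_{G_\0}(\g_\1,(\End M)_\1)$. All have the same character as $M$, so all are isomorphic to $M$. They therefore form a single closed orbit of the reductive group $\Gamma$ of even $G_\0$-automorphisms of $M$. Choose a point $A$ of this orbit that minimizes $\sum_a\tr A(x_a)A(x_a)^\dagger$. The operator $\sum_a[A(x_a)^\dagger,A(x_a)]$ is self-adjoint and lies in $\operatorname{Lie}\Gamma$. Differentiating the norm in its direction gives
\begin{equation}\label{moment}
\sum_a\big(A(x_a)^\dagger A(x_a)-A(x_a)A(x_a)^\dagger\big)=0.
\end{equation}

\emph{Step 2: the operators $x^\pm$.} Put $B(x)=A(\sigma x)^\dagger$. This is linear in $x$ and $G_\0$-equivariant, and
\begin{equation}\label{adj}
B(x)^\dagger=A(\sigma x),\qquad A(x)^\dagger=-B(\sigma x).
\end{equation}
Since $\pi(\sigma a)^\dagger=-\pi(a)$, we have
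$$\{B(x),B(y)\}=-\pi([x,y])=-\{A(x),A(y)\}.$$
Up to sign, $\mu(A,A)$ is the difference of the Casimir operators of $\g$ and $\g_\0$. It is a real scalar on each $G_\0$-isotypic component, so it is self-adjoint. Hence $\mu(B,B)=-\mu(A,A)^\dagger=-\mu(A,A)$. Moreover, $\mu(A,B)+\mu(B,A)$ is the left side of \eqref{moment}.

So $Q=A+B$ satisfies $\mu(Q,Q)=0$, and
$$R(x,y)=\{A(x),B(y)\}+\{B(x),A(y)\}.$$
By \eqref{adj}, $R(\sigma x,\sigma y)=-R(x,y)^\dagger$. Lemma \ref{trace} now reads $\sum\tr R(x_a,x_b)R(x_a,x_b)^\dagger=0$, and so $R=0$.

Put $x^\pm=\frac12(A(x)\pm B(x))$. We have shown that $\{x^+,y^+\}=\{x^-,y^-\}=0$. By \eqref{adj}, $(x^+)^\dagger=(\sigma x)^-$ and $(x^-)^\dagger=-(\sigma x)^+$.

\emph{Step 3: the grading.} By Step 2, $A_u(x)=ux^++u^{-1}x^-$ is again a $G$-module structure. For $|u|=1$ it has the same norm as $A$, because $\sum_a\tr x_a^+(x_a^-)^\dagger=-\frac14\tr\mu(Q,Q)=0$. By the Kempf--Ness theorem \cite{KN}, the vectors of minimal norm in a $\Gamma$-orbit form one orbit of the unitary subgroup. Differentiating at $u=1$, we find a self-adjoint $Y\in\operatorname{Lie}\Gamma$ with $[Y,A(x)]=B(x)$. Taking adjoints gives $[Y,B(x)]=A(x)$, and so $[Y,x^\pm]=\pm x^\pm$.

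Since $M$ is simple, we can add a real scalar to $Y$ so that its eigenvalues are even integers on $M_\0$ and odd integers on $M_\1$. Its eigenspaces are the required $M^p$.
\end{proof}

Condition \eqref{H} is preserved by direct sums and by tensor products, with the product inner product and the total grading. So we obtain the following.

\begin{corollary}\label{summand}
Every module in $\T$ is a direct summand of a Hodge module.
\end{corollary}

\section{Hodge modules over an exterior algebra}

In this section $M$ is a \emph{Hodge $\f$-module}. By this we mean a $\Lambda(\f)$-module with an inner product and an orthogonal grading refining the parity, such that \eqref{H} holds for $x\in\f$. The $T$-invariants of a Hodge module are an example. We define $E(M)$ from $M\otimes S$ as before.

\subsection{The weight grading}

\begin{lemma}\label{cliff}
Let $0\neq x\in\f$ and $y=\sigma x$. Then $M$ is an orthogonal sum of graded subspaces, stable under $x^\pm$ and $y^\pm$, of two kinds:

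(1) lines on which these four operators vanish;

(2) spaces with an orthogonal basis $m,\ x^+m,\ y^+m,\ m'=x^+y^+m$ of squared norms $1,\delta,\delta,\delta^2$, where $\delta>0$, $m$ is homogeneous, and $x^-m=y^-m=0$.

In case (2), $xym=m'-\delta m$ and $ym'=\delta ym$. In particular, $M$ is a sum of trivial and free modules over $\Lambda(x,y)$.
\end{lemma}
\begin{proof}
The adjoints of $x^+$ and $y^+$ are $y^-$ and $-x^-$. Separate $x^2=y^2=\{x,y\}=0$ by degrees. We find that $\{x^+,y^-\}=\{y^+,-x^-\}$, and that all other anticommutators of the four operators vanish. This common value is a non-negative operator commuting with all four. On its kernel they vanish. On an eigenspace with eigenvalue $\delta>0$ they are two pairs of fermionic creation and annihilation operators. This gives (2) and the formulas.
\end{proof}

Let $P$ be the parity operator. Let $h$ be the Hermitian form for which the $M^p$ are orthogonal, and which is $(-1)^{\lfloor p/2\rfloor}$ times the inner product on $M^p$. By \eqref{H}, the $h$-adjoint of $x\in\f$ is
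\begin{equation}\label{star}
x^*=P\,\sigma(x).
\end{equation}
Put $F^{(p)}=M^p\oplus M^{p+2}\oplus\cdots$. With the index $j=\lfloor p/2\rfloor$, these spaces form polarized filtrations $F$ of $M_\0$ and $M_\1$, and $\f F^{(p)}\subset F^{(p-1)}$.

Conversely, any polarized filtrations with this last property make $M$ a Hodge $\f$-module. Indeed, by \eqref{star} an element $x$ maps $M^p=F^{(p)}\cap(F^{(p+2)})^\perp$ into $F^{(p-1)}\cap(F^{(p+3)})^\perp=M^{p-1}\oplus M^{p+1}$, and then \eqref{star} is equivalent to \eqref{H}.

\begin{lemma}\label{flow}
Let $y=\sigma x$ and $t>0$. Then $e^{txy}F$ and $h$ define a Hodge $\f$-module structure on $M$. For this structure, $x$ and $y$ have operator norm at most $t^{-1/2}$.
\end{lemma}
\begin{proof}
The operator $e^{txy}$ commutes with $\f$. So we need only check the polarization and the norms, on each summand of Lemma \ref{cliff}. On a summand of the second kind, the only step of $F$ that moves is the line $\C m'$. It goes to the line spanned by
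$$m'_t=(1+t\delta)m'-t\delta^2m.$$
The signs of $h$ on $m$ and $m'$ are opposite, so $h(m'_t,m'_t)=(1+2t\delta)h(m',m')$. Hence the new filtration is polarized. Since $ym'_t=ym'$, the new value of $\delta$ is $\delta/(1+2t\delta)\leq 1/(2t)$. Finally, on such a summand $\{x,x^\dagger\}=\{y,y^\dagger\}$ is twice this value.
\end{proof}

Choose non-zero $e_i\in\g_{\beta_i}$, and put $C=\sum_ie_i\,\sigma(e_i)\in\Lambda^2\f$.

\begin{theorem}\label{weight}
The $\Lambda(\f)$-module $M$ has a grading $M=\bigoplus_kM_k$ with $\f M_k\subset M_{k-1}$, an even operator $C^+$ of degree $2$ with $[C^+,C]=k$ on $M_k$, and a new inner product, such that
$$x^\dagger=-[C^+,\sigma x]\qquad\text{for all }x\in\f.$$
\end{theorem}
\begin{proof}
By \eqref{star}, $C$ is $h$-self-adjoint. Apply Lemma \ref{flow} to $e_1,\dots,e_r$ in turn. It shows that $e^{tC}F$ is polarized for $t\geq0$. The $r$ factors commute, so any of them may be applied last. Hence every $x\in\f$ has operator norm $O(t^{-1/2})$ for $\|\cdot\|_t$.

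By Theorem \ref{schmid}(1), $xW_k\subset W_{k-1}$. So $x$ is a morphism of mixed Hodge structures, of type $(-1,0)$ from $M_\0$ to $M_\1$ and of type $(0,-1)$ from $M_\1$ to $M_\0$. The functorial splitting of $W$ therefore identifies the $\Lambda(\f)$-module $M$ with $\bigoplus_k\gr_k^WM$, on which $\f$ acts with degree $-1$. We work with the latter module and the form induced by $h$, for which \eqref{star} still holds.

By the definition of $W$, the operator $C$ extends to an $\fsl(2)$-triple as stated. By uniqueness, $C^+$ is $h$-self-adjoint. So is $w=e^Ce^{-C^+}e^C$. For a primitive vector $m\in M_k$ we have
$$w\,\frac{C^im}{i!}=(-1)^i\frac{C^{k-i}m}{(k-i)!}.$$
Let $\varepsilon$ act by $(-1)^j$ on the Hodge component of type $(j,k-j)$ of $M_k$. Since $C$ has type $(-1,-1)$, Theorem \ref{schmid}(3) shows that $h(w\varepsilon\,\cdot,\cdot)$ is an inner product. From the types of $x$ we get $\varepsilon x\varepsilon=Px$. So for this inner product
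$$x^\dagger=(wPxw^{-1})^*=w^{-1}P\sigma(x)Pw=-w^{-1}\sigma(x)w.$$
Finally, $\sigma(x)$ has weight $-1$ and commutes with $C$. If non-zero, it is the lowest vector of a two-dimensional representation of $\fsl(2)$. So $w^{-1}\sigma(x)w=[C^+,\sigma x]$.
\end{proof}

\begin{corollary}\label{HL}
(1) The space of vectors in $M_0$ killed by $\f$ is a direct summand of $M$.

(2) For all $x\in\f$ and $k\geq0$, the map $C^k:(M_x)_k\to(M_x)_{-k}$ is bijective.
\end{corollary}
\begin{proof}
(1) Such a vector has weight $0$ and is killed by $C$. So it is killed by $C^+$, and then by every $x^\dagger$. Hence the orthogonal complement is a submodule.

(2) The operator $\{x,x^\dagger\}$ has degree zero. Its commutator with $C$ is a multiple of $\{x,\sigma x\}=0$. So it commutes with $\fsl(2)$. Its kernel is therefore an $\fsl(2)$-submodule, and it maps isomorphically onto $M_x$.
\end{proof}

\subsection{Extension of sections}

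\begin{theorem}\label{sections}
(1) The dimension of $M_x$ is constant on an open set $U\subset\f$ whose complement has codimension at least two.

(2) There is a direct summand $M'$ of $M$, with trivial action of $\f$, such that the natural map from $M'$ to the degree zero part $E(M)_0$ is bijective.
\end{theorem}
\begin{proof}
Use Theorem \ref{weight} to make $M\otimes S$ a complex $\K$, with $\K^j=M_{-j}\otimes S$. Let $\p\subset S$ be a prime of height $c$, with zero set $Z$. Let $x$ be a smooth point of $Z$, near which the differentials have constant rank along $Z$. Any cycle at $x$ extends to a family of cycles along $Z$. Differentiating, we see that the tangent space $T_xZ\subset\f$ acts by zero on $M_x$.

Hence $C^k=0$ on $M_x$ for $2k>c$. By Corollary \ref{HL}(2), $(M_x)_k=0$ for $2|k|>c$. Thus $\K_\p$ is homotopy equivalent to a complex of free modules in degrees $|j|\leq c/2$. Taking $c\leq1$ proves (1). It also shows that $H^j(\K)$ is torsion for $j\neq0$. For any $c$ we get the vanishing of local cohomology
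\begin{equation}\label{local}
H^i_\p(\K_\p)=0\qquad\text{for }i<c/2.
\end{equation}
Apply \eqref{local} to an associated prime of the lowest non-zero cohomology module. This shows that $H^j(\K)=0$ for $j<0$.

We claim that $\mathcal H=H^0(\K)$ is reflexive. If $c\leq1$, then $\mathcal H_\p$ is free. If $c\geq3$, then for $i=0,1$ the module $H^i_\p(\mathcal H_\p)$ embeds in $H^i_\p(\K_\p)=0$, so the depth is at least two. It remains to treat $c=2$.

Let $t_1,t_2$ be local equations of $Z$ at $x$, and let $y_1,y_2\in\f$ be dual to their differentials. Over the local ring $\mathcal O$ of $x$, a minimal model of $\K$ has the form
$$\mathcal O^k\xrightarrow{t_1a_1+t_2a_2}\mathcal O^l\xrightarrow{t_1b_1+t_2b_2}\mathcal O^k.$$
The values of $a_i$ and $b_i$ at $x$ give the action of $y_i$ on $M_x$. On $M_x$ the operator $C$ is a multiple of $y_1y_2$, so $y_1y_2:(M_x)_1\to(M_x)_{-1}$ is bijective. Since $y_i^2=0$, it follows that $(b_1,b_2):\mathcal O^l\to\mathcal O^{2k}$ is surjective. So the kernel of the second differential is the direct sum of $\Ker(b_1,b_2)$ and the module $\mathcal O^k$ of Koszul syzygies. The component of the first differential in this $\mathcal O^k$ equals $\pm y_1y_2$ at $x$, so it is invertible. Hence $\mathcal H$ is free near $x$, and the claim follows.

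Thus $E(M)=\mathcal H$. Boundaries have positive polynomial degree. So $E(M)_0$ is exactly the space of vectors in $M_0$ killed by $\f$, and (2) follows from Corollary \ref{HL}(1).
\end{proof}

\section{Fullness of the fiber functor}

\begin{proof}[Proof of Theorem \ref{full}]
Let $M,M'\in\T$. By Corollary \ref{summand} and Theorem \ref{sections}(1), outside codimension two $E(M)$ is the vector bundle with fibers $(M^T)_x$. The module $(M\otimes M')^T$ is the sum of $M^T\otimes M'^T$ and of products of non-zero $T$-weight spaces. These products are acyclic for very general $x$, so they do not contribute to $E$. By the K\"unneth formula, $E$ is compatible with duals and reflexive tensor products. It therefore suffices to study the map
$$M^G\to E(M)_0^{\oN}.$$

Theorem \ref{sections}(2) has two consequences, both of which pass to direct summands:

(a) the map $M^D\to E(M)_0$ is surjective;

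(b) every non-zero element of $E(M)_0$ pairs non-trivially with $E(M^*)_0$.

\noindent For (b), use the linear forms that factor through the projection onto the trivial summand.

Let $s\in E(M)_0^{\oN}$. Representations of $\oN$ are semisimple, so by (a) $s$ is the class of some $v\in M^N$. Let $\tilde v\in(\C[G/N]\otimes M)^G$ be the element whose value at the base point is $v$. By Theorem \ref{split} there is a $G$-map $\iota:\C[G/N]\to\C$ with $\iota(1)=1$. Put $v'=(\iota\otimes1)\tilde v\in M^G$.

If $x$ is very general, Lemma \ref{point} shows that $\iota$ and evaluation at the base point induce the same map on $\C[G/N]_x$. So $v$ and $v'$ have the same class in $M_x$. Very general points are Zariski dense, and hence $v'$ maps to $s$. This proves fullness.

If $v\in M^G$ maps to zero, then every composition $\C\xrightarrow{v}M\to\C$ is zero, so $v$ is negligible. Suppose that $v$ maps to $s\neq0$. By (b) and semisimplicity, $s$ pairs non-trivially with an element of $E(M^*)_0^{\oN}$. By fullness this element comes from a morphism $M\to\C$. So $v$ is not negligible.
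\end{proof}

\section{Tensor products for $F(4)$ and $G(3)$}

\begin{proof}[Proof of Theorem \ref{one}]
Let $r=1$ and $M\in\T$. By Lemma \ref{cliff} and the Krull--Schmidt theorem, $M^T$ is a sum of trivial and free $\Lambda(\f)$-modules. So $E(M)=\overline M\otimes S$, where $\overline M=E(M)_0$. By Theorem \ref{full}, $M\mapsto\overline M$ is a fully faithful tensor functor from $\oT$ to representations of $\oN$.

(1) Recall that projective and injective $G$-modules coincide (see \cite[\S2]{SS1}). Let $M\in\T$ be indecomposable, and let $j:L\to M$ be the inclusion of a simple submodule. If $j$ is not negligible, then $M=L$ and $\sdim M\neq0$.

Otherwise the corresponding vector $v\in(L^*\otimes M)^G$ has zero class in $E(L^*\otimes M)$. So it lies in a free summand $I$ of $(L^*\otimes M)^T$, and $I$ is an injective $D$-module. By Theorem \ref{split}, $v$ factors as
$$\C\to\operatorname{Ind}_D^GI\to\C[G/D]\otimes L^*\otimes M\to L^*\otimes M.$$
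Induction preserves injectivity, so $j$ factors through a (possibly infinite-dimensional) injective $G$-module. It therefore extends to a map from the injective hull of $L$ to $M$. This map is injective, and so $M$ is projective.

(2) For $F(4)$ we use the coordinates of \cite{M}, in which $(\epsilon_i,\epsilon_i)=1$ and $(\delta,\delta)=-3$. Take $\beta=\frac12(\epsilon_1+\epsilon_2+\epsilon_3+\delta)$. An integral weight $\l=\sum\l_i\epsilon_i+\l_4\delta$ is trivial on $T$ if and only if $\l_1+\l_2+\l_3=3\l_4$. In that case $\l-2\l_4\beta$ lies in the root lattice of $\fsl(3)$. Hence $\oN^\circ=PGL(3)\times\C^*$, where $\C^*$ acts on $\f$ with weights $\pm1$.

For $G(3)$ take $\beta=\epsilon_1+\epsilon_2+\delta$. The integral weights orthogonal to $\beta$ form the lattice $\Z(\epsilon_1-\epsilon_2)\oplus\Z\beta$. Hence $\oN^\circ=PGL(2)\times\C^*$.

In both cases $\dim T=1$ and the Weyl group contains $-1$, so $\oN$ has two components. A lift of $-1$ preserves $\omega$ and exchanges the two root lines in $\f$. For $F(4)$ it acts on $\fsl(3)$ by an outer automorphism. Let $\s=\fsl(3)$ or $\fsl(2)$ respectively. Then the action on $\s\oplus\f$ identifies $\oN$ with the stated group.

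It remains to see that this faithful representation lies in the image of our functor. For the adjoint module, $\overline\g$ contains $\s$, because $\g^T\cong\mathfrak{gl}(1|1)\oplus\s$. The trivial module is not projective, so $\Ext^1_G(\C,L)\neq0$ for some simple $L$. By Theorem \ref{split}, $\Ext^1_D(\C,L)=\f^*\otimes\overline L$ then has a non-zero $\oN$-invariant. So $\overline L$ contains the irreducible representation $\f$, up to parity.
\end{proof}

\section{Tensor products for $GL(n|n)$}

\subsection{Connectedness and invertible objects}

Let $G=GL(V)$ with $V=\C^{n|n}$, and write $\g=\g_{-1}\oplus\g_0\oplus\g_1$. We use the following known facts.

\begin{itemize}
\item[(A)] Tensoring with $\Ber$ translates the diagram by $1$. Duality reflects it by $i\mapsto1-i$ \cite{HW1}.
\item[(B)] For a root vector $e_1\in\g_1$, we have $(X_\l)_{e_1}\cong\bigoplus_cX_{\l\setminus c}$ over $GL(n-1|n-1)$, where $c$ runs over the outermost cups. This is the main theorem of \cite{HW1}.
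\item[(C)] Suppose that $\nu<\l$ and that there is a non-split extension between $X_\l$ and a parity shift of $X_\nu$. Then the set of left endpoints of $\l$ is obtained from that of $\nu$ by moving one of them to the right end of its cup \cite{BS,MS}.
\item[(D)] Write $X_i=X_{(i,0,\dots,0)}$ and $X_{-1}=0$. For $1\leq i<n$, the module $S^iV\otimes\Lambda^iV^*$ has a direct summand with Loewy layers $X_{i-1}$, $X_i\oplus X_{i-2}$, $X_{i-1}$, up to parity \cite{HW3}.
\end{itemize}

Take $\beta_i=\epsilon_i-\delta_i$, and let $e=\sum e_i\in\g_1$ be the identity matrix. Put $\Phi(M)=M_e$. The stabilizer of $e$ is the diagonal subgroup $\Delta\cong GL(n)$. It acts trivially on $\Phi(M)$, because $\operatorname{Lie}\Delta=[e,\g_{-1}]$. The torus $T$ is the maximal torus of $\Delta$. The group $N_\0$ is generated by the maximal torus of $G_\0$ and by $S_n\subset\Delta$.

\begin{lemma}\label{Phi}
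For $M\in\T_n^+$, the space $\Phi(M)$ is even, and $E(M)$ is a vector bundle near $e$ with fiber $\Phi(M)$. The functor $\Phi$ kills negligible morphisms in $\T_n^+$. The functor $M\mapsto M_{e_1}$ takes them to negligible morphisms in $\T^+_{n-1}$.
\end{lemma}
\begin{proof}
The double complex $(M,e_1,e-e_1)$ gives a spectral sequence from $\Phi(M_{e_1})$ to $\Phi(M)$. By (B) and induction, the first space is even. So the sequence degenerates and $\Phi(M)$ is even. Thus $\dim(M^T)_x$ takes its least possible value at $x=e$, which gives the first statement. The second follows from Theorem \ref{full}.

If $v\in M^G$ has a non-negligible class in $M_{e_1}$, then its class in $\Phi(M_{e_1})$ is non-zero. By degeneration its class in $\Phi(M)$ is non-zero. So $v$ is not negligible.
\end{proof}

We take $H_n$ to be the Tannaka group of $\Phi$. As in \cite{HW2}, we obtain a homomorphism $H_{n-1}\to H_n$ with
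\begin{equation}\label{branch}
V_\l|_{H_{n-1}}\cong\bigoplus_cV_{\l\setminus c}.
\end{equation}

\begin{proof}[Proof of Theorem \ref{GL}(1)]
Let $\Gamma$ be a finite quotient of $H_n$. The functions on $\Gamma$ form a commutative algebra $A$ in $\oT$, with non-degenerate trace form and with $\Hom(\C,A)=\C$. So $E(A)$ defines a finite \'etale cover, of degree $|\Gamma|$, of an open set $U\ni e$. The complement of $U$ in $\f$ has codimension at least two. Hence $U$ is simply connected and the cover is trivial.

Its $|\Gamma|$ primitive idempotents are fixed by any connected group acting on the cover. So they have degree zero and are $\oN^\circ$-invariant. They are also fixed by $S_n$, which acts trivially on the fiber at $e$. By Theorem \ref{full}, $|\Gamma|=\dim\Hom(\C,A)=1$. So $H_n$ is connected.

Now let $M\in\T_n^+$ have superdimension one. Then $E(M)$ is reflexive of rank one, hence free. Take a general $x\in\f$. By Lemma \ref{cliff}, the corresponding line bundle is trivial on the projective line through $x$ and $\sigma x$. So $E(M)$ is generated in degree zero, by a character of $\oN$. This character is trivial on $S_n$, as we see at the point $e$. On the maximal torus it is $S_n$-invariant and trivial on $T$. Hence it is a power $\Ber^k$. By Theorem \ref{full}, $M\cong\Ber^k$ in $\oT$.
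\end{proof}

It follows that $V_\l\cong V_\mu$ over $G_n$ if and only if $\mu$ is a translate of $\l$. In particular, $V_\l$ is self-dual over $G_n$ if and only if $\l$ is symmetric.

\subsection{Exterior powers}

In this subsection we grade $M$ and $\Phi(M)$ by the eigenvalues of the identity of $V_\0$. We write $M_{(j)}$ and $\Phi^j(M)$ for the components. The top component of $X_\l$ has degree $|\l|$ and equals $L_0(\l)=S_\l V_\0\otimes(S_\l V_\1)^*$. The rectangular partition $(b^a)$ has the diagram $\l(a,b,0)$.

\begin{lemma}\label{top}
Let $\l=(b^a)$ and $n>a+b$. Suppose that the composition factors of $M$ are parity shifts of modules $X_\nu$, with $\nu$ a partition contained in $\l$. Suppose also that $\Phi^{ab}(M)$ is even and non-zero. Then there is a morphism $\varphi:M\to X_\l$ with $\Phi(\varphi)\neq0$.
\end{lemma}
\begin{proof}
The top component $M_{(ab)}$ is a multiple of $L_0(\l)$, and $L_0(\l)^\Delta$ is a line. Also,
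$$\Phi^{ab}(M)=M_{(ab)}^\Delta\big/eM^\Delta_{(ab-1)}.$$
So there is a non-zero even $G_\0$-map $M\to L_0(\l)$ that kills $eM^\Delta_{(ab-1)}$. It also kills $\g_{-1}M$. Hence it gives a morphism $\varphi$ to the coinduced module $Q=\Hom(\Lambda(\g_1),L_0(\l))$, whose socle is $X_\l$. The image $M'$ of $\varphi$ satisfies $eM'^\Delta_{(ab-1)}=0$, and $\Phi^{ab}(M)$ maps onto $\Phi^{ab}(M')=\C$. We must show that $M'=X_\l$.

If not, $M'$ contains a non-split extension of a parity shift of some $X_\nu$, $\nu\subsetneq\l$, by $X_\l$. By (C), $\nu$ is $\l$ with its corner box removed. So $M'$ contains the unique copy of $L_0(\nu)$ in $Q_{(ab-1)}$. As a $\Delta$-module, $Q_{(ab-1)}=\End(\C^{n*}\otimes S_\l\C^n)$, and $e$ acts on it by the partial trace, up to sign. The invariant vector of $L_0(\nu)$ is the projector onto $S_\nu\C^n$. Its trace is non-zero, and so is its partial trace. This contradicts $eM'^\Delta_{(ab-1)}=0$.
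\end{proof}

\begin{theorem}\label{wedge}
Over $G_n$ we have $V_{\l(a,b,d)}\cong\Lambda^aV_{\l(1,a+b-1,d)}$.
\end{theorem}
\begin{proof}
Put $k=a+b$, and suppose first that $d=0$ and $n>k$.

The summands in (D) are killed by $\Phi$, since $\Phi(V)=0$. By Lemma \ref{Phi}, each $\Phi(X_i)$ lies in degrees of one parity. The long exact sequences then give $p_i+p_{i-2}=(q+q^{-1})p_{i-1}$ for the graded dimensions $p_i$ of $\Phi(X_i)$. So $\Phi(X_{k-1})$ is one-dimensional in each of the degrees $k-1,k-3,\dots,1-k$.

Let $M_a$ be the sum of the non-negligible indecomposable summands in a decomposition of $\Lambda^aX_{k-1}$. Then $\Phi(M_a)=\Lambda^a\Phi(X_{k-1})$, and so $\Phi^{ab}(M_a)\neq0$. By Theorem \ref{GL}(1), $M_k$ is a power of $\Ber$. It is trivial, because $\Phi(M_k)$ has degree zero. Hence
$$M_a\cong M_b^*.$$

Let $X_\nu$ be a composition factor of $M_a$, up to parity. All factors have this form, because non-negligible indecomposable modules lie in maximally atypical blocks. Now $X_\nu$ is a subquotient of the product of $(S^{k-1}V)^{\otimes a}$ and a tensor power of $V^*$. Pieri's rule for $GL(V_\0)$ gives $\nu_{a+1}\leq0$. That is, at most $a$ left endpoints of $\nu$ exceed $-a$. The same argument for $M_b$, together with (A), shows that at most $b$ right endpoints of $\nu$ are at most $b$.

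Since $n>a+b$, some cup encloses the whole interval $[1-a,b]$. All $a+b$ points of this interval are therefore endpoints, exactly $a$ of them left and $b$ of them right. So no left endpoint exceeds $b$, and no right endpoint is at most $-a$. The other $n-a$ left endpoints must then fill the interval $[1-n,-a]$. Thus $\nu$ is a partition contained in $(b^a)$.

By Lemmas \ref{top} and \ref{Phi}, $X_{(b^a)}$ is a direct summand of $M_a$. By \eqref{branch} its superdimension is $\binom ka=\sdim M_a$. So $M_a=X_{(b^a)}$. Restriction to $H_k$ gives the case $d=0$, $n=k$.

Finally we use induction on $d$, for all $n$ at once. Let $W_a=V_{\l(a,n-a,d+1)}$, and let $W_0$ and $W_n$ be trivial. Restrict the statement for $\l(a,n+1-a,d)$ from $G_{n+1}$ to $G_n$. We obtain $\Lambda^a(W_1\oplus\C)\cong W_a\oplus W_{a-1}$. Induction on $a$ gives $\Lambda^aW_1\cong W_a$.
\end{proof}

\subsection{The derived group}\label{derived}

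\begin{lemma}\label{index}
Let $\fa\subset\fsl(W')$ be semisimple and irreducible, and let $\s\subset\fa$ be a subalgebra. Suppose that $W'$ is the sum of a trivial $\s$-module and one of the following:

(a) $W$, where $\s=\fsl(W)$ and $\dim W\geq2$;

(b) $W$, where $\s=\fso(W)$ or $\fsp(W)$ and $\dim W\geq6$;

(c) $W\oplus W^*$, where $\s=\fsl(W)$ and $\dim W\geq6$.

\noindent Then $\fa$ is simple and equals $\fsl(W')$, $\fsp(W')$ or $\fso(W')$. The last does not occur in case (a).
\end{lemma}
\begin{proof}
Normalize the Dynkin index to be $1$ on the standard module of $\fsl$. The $\s$-module $W'$ has index at most $2$, and index $1$ in case (a).

If $\fa$ is not simple, then $W'=W_1\otimes W_2$ with $\dim W_i\geq2$. Its index over $\s$ is $i_1\dim W_2+i_2\dim W_1$, where $i_1,i_2$ are the indices of the factors. This forces $W'$ to be the sum of two isomorphic $\s$-modules, which it is not.

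So $\fa$ is simple, and the index of $W'$ over $\fa$ divides its index over $\s$. By \cite{Dy}, the irreducible linear simple Lie algebras of index $1$ are $\fsl$ and $\fsp$. Those of index $2$ are $\fso$, $G_2$ in dimension $7$, and $B_3$ in dimension $8$. In cases (b) and (c), $\s$ has rank at least $3$, which excludes $G_2$. The simple subalgebras of rank $3$ in $B_3$ are $B_3$ and $A_3$. On the spin module they have no constituent of the stated kind.
\end{proof}

\begin{lemma}\label{comb}
Let $\l$ have at least two outermost cups, and suppose that $\ell(\l)\geq3$ and $n\geq4$. Then there is an outermost cup $c$ such that $\mu=\l\setminus c$ has $\ell(\mu)\geq3$, and one of the following holds:

(i) no other diagram $\l\setminus c'$ in \eqref{branch} is equivalent to $\mu$;

(ii) exactly one other is, it is a reflection of $\mu$, and $\mu$ is not symmetric.
\end{lemma}
\begin{proof}
Let $c_1,\dots,c_k$ be the outermost cups from left to right, and put $\l^i=\l\setminus c_i$. The \emph{size} of a cup is the number of cups it encloses, itself included.

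Let $k=2$. If $c_1$ has size $1$, take $\mu=\l^2$. It has more outermost cups than $\l^1$, so (i) holds. The case where $c_2$ has size $1$ is the same. Otherwise take $\mu=\l^1$. It is not a translate of $\l^2$, since its first outermost cup is smaller. If it is a reflection of $\l^2$, then $c_1$ and $c_2$ have the same size. In that case the first and last outermost cups of $\mu$ have different sizes, so (ii) holds.

Let $k\geq3$ and $\ell(\l^2)\geq3$. Take $\mu=\l^2$. The diagrams $\l^1$ and $\l^k$ are shorter than $\mu$. An equivalence of $\mu$ with $\l^j$, where $2<j<k$, preserves the two extreme points. So it is the reflection $\tau$ exchanging them. If $\tau\l\neq\l$, then comparing $\tau\l\setminus\tau c_2=\l\setminus c_j$ with its image under $\tau$ gives $\{c_j\}=\l\setminus\tau\l=\{c_2\}$, which is absurd. So $\tau\l=\l$ and $c_j=\tau c_2$. Then $\tau\mu\neq\mu$, and (ii) holds.

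In the remaining case, $\l$ consists of three nests, of sizes $a,1,b$. We may assume that $a\geq2$. Take $\mu=\l^1$, with sizes $a-1,1,b$. It is not equivalent to $\l^2$, which has $\ell=2$. It can be equivalent to $\l^3$ only by a reflection and with $a=b$. In that case $\mu$ is not symmetric.
\end{proof}

\begin{proof}[Proof of Theorem \ref{GL}(2) and (3)]
We use induction on $n$, the case $n=1$ being clear. Let $\fa_\l$ be the Lie algebra of the image of $G_n$ in $GL(V_\l)$. By part (1) it is semisimple and irreducible. We first find it for each $\l$.

Let $\l=\l(1,k-1,d)$. We claim that $\fa_\l=\fsl(k)$. This is clear for $k=2$, and for $k<n$ it follows by restriction to $G_{n-1}$. For $k=n\geq3$, the restriction is $\C^{n-1}\oplus\C$. So Lemma \ref{index}(a) applies, and $V_\l$ is not self-dual. This proves the claim. Theorem \ref{wedge} now describes all $\l$ with $\ell(\l)=2$.

Let $\ell(\l)\geq3$. We claim that $\dim V_\l\geq6$ and that $\fa_\l$ is as stated in the theorem. We also claim that $\fa_\l$ can be orthogonal only if $\dim V_\l\geq10$.

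If $\l$ has one outermost cup $c$, then $V_\l$ restricts to $V_{\l\setminus c}$, and $\l\setminus c$ is symmetric exactly when $\l$ is. The claims follow by induction.

If $n=3$, then $\l$ consists of three cups of size $1$, and $\dim V_\l=6$. Removing the middle cup leaves a larger gap than removing either of the others. So one factor $SL(2)$ of $G_2$ acts non-trivially on exactly one summand of \eqref{branch}, and Lemma \ref{index}(a) applies.

In all other cases, take $\mu$ from Lemma \ref{comb}. By induction, the factor $G_\mu$ of $G_{n-1}$ acts trivially on the summands whose diagrams are not equivalent to $\mu$. So Lemma \ref{index} applies with $W=V_\mu$. It gives $\fa_\l$, since $V_\l$ is self-dual exactly when $\l$ is symmetric. Suppose that $\l$ is symmetric. If it has two outermost cups, then $\dim V_\l=2\dim V_\mu\geq12$. If it has more, every summand of \eqref{branch} has dimension at least $2$, so $\dim V_\l\geq10$. This proves the claims.

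Now choose the diagram $\l(1,k-1,d)$ for each $(k,d)\in I_n$, and one diagram in each equivalence class with $\ell\geq3$. Each chosen $\fa_\l$ is a simple quotient of $\operatorname{Lie}G_n$. It has type $\fsl(m)$, or $\fsp(m)$ with $m\geq6$, or $\fso(m)$ with $m\geq10$. These Lie algebras are pairwise non-isomorphic, and their automorphisms preserve the standard module up to duality.

So if two chosen diagrams gave the same quotient, their representations would be isomorphic or dual over $G_n$. By part (1) the diagrams would be equivalent, and hence equal. The quotients are therefore distinct, and $G_n$ maps onto every finite subproduct of the product in (2). The map to the whole product is injective, because by Theorem \ref{wedge} the chosen representations generate all the $V_\l$ over $G_n$. This proves (2) and (3).
\end{proof}

\begin{thebibliography}{99}
\bibitem{ADHM} M. Atiyah, V. Drinfeld, N. Hitchin, and Yu. Manin. Construction of instantons. \emph{Phys. Lett. A}, 65, 1978.
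\bibitem{BS} J. Brundan and C. Stroppel. Highest weight categories arising from Khovanov's diagram algebra IV: the general linear supergroup. \emph{J. Eur. Math. Soc.}, 14, 2012.
\bibitem{C} K. Corlette. Flat $G$-bundles with canonical metrics. \emph{J. Differential Geom.}, 28, 1988.
\bibitem{D1} P. Deligne. Th\'eorie de Hodge II. \emph{Publ. Math. IH\'ES}, 40, 1971.
\bibitem{D2} P. Deligne. Cat\'egories tensorielles. \emph{Mosc. Math. J.}, 2, 2002.
\bibitem{DS} M. Duflo and V. Serganova. On associated variety for Lie superalgebras. arXiv:math/0507198.
\bibitem{Dy} E. Dynkin. Semisimple subalgebras of semisimple Lie algebras. \emph{Mat. Sbornik}, 30, 1952.
\bibitem{EO} P. Etingof and V. Ostrik. On semisimplification of tensor categories. In \emph{Representation Theory and Algebraic Geometry}. Birkh\"auser, 2022.
\bibitem{GHSS} M. Gorelik, C. Hoyt, V. Serganova, and A. Sherman. The Duflo--Serganova functor, vingt ans apr\`es. \emph{J. Indian Inst. Sci.}, 102, 2022.
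\bibitem{GN} F. Guill\'en and V. Navarro Aznar. Sur le th\'eor\`eme local des cycles invariants. \emph{Duke Math. J.}, 61, 1990.
\bibitem{HW1} T. Heidersdorf and R. Weissauer. Cohomological tensor functors on representations of the general linear supergroup. \emph{Mem. Amer. Math. Soc.}, 270, 2021.
\bibitem{HW2} T. Heidersdorf and R. Weissauer. On classical tensor categories attached to the irreducible representations of the general linear supergroups $GL(n|n)$. \emph{Selecta Math.}, 29, 2023.
\bibitem{HW3} T. Heidersdorf and R. Weissauer. Pieri type rules and $GL(2|2)$ tensor products. \emph{Algebr. Represent. Theory}, 24, 2021.
\bibitem{K} V. Kac. Representations of classical Lie superalgebras. In \emph{Lecture Notes in Math.}, 676. Springer, 1978.
\bibitem{KN} G. Kempf and L. Ness. The length of vectors in representation spaces. In \emph{Lecture Notes in Math.}, 732. Springer, 1979.
\bibitem{M} L. Martirosyan. The representation theory of the exceptional Lie superalgebras $F(4)$ and $G(3)$. arXiv:1309.0418.
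\bibitem{MS} I. Musson and V. Serganova. Combinatorics of character formulas for the Lie superalgebra $\mathfrak{gl}(m,n)$. \emph{Transform. Groups}, 16, 2011.
\bibitem{SaSc} C. Sabbah and C. Schnell. Degenerating complex variations of Hodge structure in dimension one. Preprint, 2022.
\bibitem{Sa} M. Saito. Modules de Hodge polarisables. \emph{Publ. RIMS}, 24, 1988.
\bibitem{Sc} W. Schmid. Variation of Hodge structure: the singularities of the period mapping. \emph{Invent. Math.}, 22, 1973.
\bibitem{Se} V. Serganova. On the superdimension of an irreducible representation of a basic classical Lie superalgebra. In \emph{Lecture Notes in Math.}, 2027. Springer, 2011.
\bibitem{SS1} V. Serganova and A. Sherman. Splitting quasireductive supergroups and volumes of supergrassmannians. arXiv:2206.07693.
\bibitem{SS2} V. Serganova and A. Sherman. Localization theorem for homological vector fields. arXiv preprint.
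\bibitem{SSV} V. Serganova, A. Sherman, and D. Vaintrob. Sylow theorems for supergroups. arXiv:2404.11077.
\bibitem{SV} V. Serganova and D. Vaintrob. Localization for CS manifolds and volume of homogeneous superspaces. arXiv preprint.
\bibitem{Si} C. Simpson. Higgs bundles and local systems. \emph{Publ. Math. IH\'ES}, 75, 1992.
\end{thebibliography}
\end{document}
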